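\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\load}{load}

\title{Decomposing uniform hypergraphs into few tight paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1968, Lov\'asz proved that every graph on $n$ vertices decomposes into $O(n)$ paths. For $r$-uniform hypergraphs and tight paths, a greedy argument gives $O(n^{r-1}\log n)$ paths, while the complete hypergraph requires $\Omega(n^{r-1})$. We prove that $O(n^{r-1})$ tight paths always suffice. In fact, the number of paths can be bounded by the size of the shadow times a polynomial in~$r$.
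\end{abstract}

\maketitle

\section{Introduction}

An \emph{$r$-graph} is a finite set of $r$-element sets, called edges, and a \emph{decomposition} of an $r$-graph is a partition of its edges. A \emph{tight path} consists of all sets of $r$ consecutive vertices in a sequence of at least $r$ distinct vertices. For $r=2$ these are the usual paths. Gallai conjectured that every connected graph on $n$ vertices decomposes into at most $\lceil n/2\rceil$ paths, and Lov\'asz~\cite{Lo} proved that $n$ paths suffice for every graph (see~\cite{DK} for the bound $2n/3$).

A tight path on at most $n$ vertices has at most $n-r+1$ edges, so the complete $r$-graph cannot be decomposed into fewer than $\frac1r\binom n{r-1}$ tight paths. The hypergraph counterpart of Lov\'asz's theorem is therefore the following. To our knowledge it has been open for every $r\ge3$, although we cannot point to a printed source for the question.

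\begin{problem}\label{prob}
Given $r$, is there a constant $C_r$ such that every $r$-graph on $n$ vertices admits a decomposition into at most $C_rn^{r-1}$ tight paths?
\end{problem}

Earlier work on tight paths in arbitrary $r$-graphs is mostly about finding one long path. This is the case for the path version of Kalai's conjecture (see~\cite{FF}), and for the bounds of Gy\H ori, Katona and Lemons~\cite{GKL} and of F\"uredi, Jiang, Kostochka, Mubayi and Verstra\"ete~\cite{FJKMV}. Let $\partial H$ be the \emph{shadow} of $H$, that is, the set of $(r-1)$-sets contained in its edges. Every nonempty $H$ contains a tight path with at least $|H|/|\partial H|$ edges. Removing longest paths one by one thus gives a decomposition into $O(|\partial H|\log n)$ tight paths, and we know of no better general bound. The zigzag paths of~\cite{FJKMV} use each edge several times, so they do not form a decomposition. Exact decompositions into tight paths, cycles or tours have been found in $r$-graphs of large codegree~\cite{GJKO,LPS}.

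Cycles do not help with Problem~\ref{prob}. It was recently proved that every graph decomposes into $O(n)$ cycles and edges~\cite{OA,Kim}. For $r\ge3$, however, Janzer~\cite{Ja} constructed $r$-graphs with $\Omega(n^{r-1}\log n/\log\log n)$ edges and no tight cycle at all.

We solve Problem~\ref{prob} for every $r$. More precisely, we show that there is an absolute constant $c$ such that every $r$-graph $H$ decomposes into at most $r^c|\partial H|$ tight paths (Theorem~\ref{thm:main}). By the example above, this is best possible up to a polynomial in $r$. The same bound, with another $c$, follows for loose paths and for paths with any other overlap.

Our approach resembles the method with which Botler, Mota, Oshiro and Wakabayashi~\cite{BMOW} proved the path case of the Bar\'at--Thomassen conjecture~\cite{BT}. They record trails as vertex sequences, called trackings, and lengthen them at their ends. Repeated vertices are removed by exchanges that keep the number of ends at each vertex unchanged. An exchange is available because a vertex has more hanging edges than one trail can block. Their Disentangling Lemma, like the proof of Lov\'asz, reverses a segment of a trail, and this cannot be done in a tight path. We use a similar invariant and a similar way of counting, but we choose each exchange before a repetition occurs. Our exchanges also resemble the walkers that trade places in Friedgut's proof (see~\cite{Wi}) of a theorem of Graham and Kleitman~\cite{GK}.

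The exchanges produce a fractional family of tight paths. We round it by a random greedy process in the spirit of R\"odl~\cite{Ro}. The last step is a cover-down as in iterative absorption~\cite{BKLO}, in which we eliminate $(r-1)$-sets instead of vertices.

Section~\ref{sec:not} fixes the notation and contains two elementary probabilistic lemmas. Section~\ref{sec:exch} is devoted to our main tool, the \emph{Exchange Lemma}, and to the configurations to which it is applied. In Section~\ref{sec:cover} we show that a set of edges can be covered by few edge-disjoint tight paths if a reserve of optional edges is available. In Section~\ref{sec:main} we find such reserves and prove the main result. Figure~\ref{fig} shows how these parts depend on each other.

\begin{figure}[h]
\centering
\begin{tikzpicture}[box/.style={draw,thick,align=center,font=\small,minimum height=1.1cm}]
\node[box] (a) at (-4.6,0) {Lemma~\ref{lem:exch}\\Exchange Lemma};
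\node[box] (b) at (0,0) {Lemma~\ref{lem:crown}\\Crowns give switches};
\node[box] (c) at (4.6,0) {Lemmas~\ref{lem:var} and~\ref{lem:stop}\\Deviations};
\node[box] (d) at (0,1.8) {Lemma~\ref{lem:cover}\\Covering Lemma};
\node[box] (e) at (0,3.6) {Theorem~\ref{thm:main}\\Tight path decomposition};
\draw[->,thick] (a)--(d);
\draw[->,thick] (b)--(d);
\draw[->,thick] (c)--(d);
\draw[->,thick] (d)--(e);
\end{tikzpicture}
\caption{The structure of the proof.}\label{fig}
\end{figure}

\section{Notation and auxiliary results}\label{sec:not}

Since the case $r=2$ is Lov\'asz's theorem, we assume from now on that $r\ge3$. In the proofs, $O(z)$ denotes a quantity that is at most $r^{c}z$ for some absolute constant $c$. For a real number $z$, we put $z_+=\max\{z,0\}$.

\subsection{Trackings and states}

The \emph{faces} of an edge are its subsets of size $r-1$. A \emph{state} is an ordering of a face. Adapting the terminology of~\cite{BMOW}, a \emph{tracking} is either a state or a sequence of at least $r$ distinct vertices in which any $r$ consecutive vertices form an edge. Its first $r-1$ vertices form its \emph{initial state}, and its last $r-1$ vertices form its \emph{final state}. A tracking with $k$ edges has exactly $k$ vertices outside its final state.

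Suppose that the final state $x$ of a tracking $P$ is the initial state of a tracking $P'$, and that $P$ and $P'$ have no common vertex outside $x$. Then we can \emph{append} $P'$ to $P$. The result is a tracking whose edges are those of $P$ followed by those of $P'$.

The next fact is immediate from the definition of a tight path.

\begin{fact}\label{fact}
In a tight path, each vertex lies in at most $r$ edges and each face lies in at most two edges. Two edges with a common face are consecutive.
\end{fact}

\subsection{Deviations of random processes}

All our probability spaces are finite. The first lemma bounds an upper deviation after one random step.

\begin{lemma}\label{lem:var}
If $Z$ is a random variable with $\E Z\le\mu$, then $\E(Z_+^2)\le\mu_+^2+\Var Z$.
\end{lemma}

\begin{proof}
We have $Z\le Z-\E Z+\mu_+$, and hence $Z_+^2\le(Z-\E Z+\mu_+)^2$. Take expectations.
\end{proof}

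Given a random process, we write $\E_i$ for the expectation conditioned on its history up to time $i$.

\begin{lemma}\label{lem:stop}
For $0\le i\le I$, let $\Psi_i$ and $B_i\ge0$ be determined by the history up to time $i$. Suppose that $\Psi_0=0$ and $\E_i\Psi_{i+1}\le\Psi_i+B_i$ for $i<I$. Then $\E\Psi_T\le\sum_{i<I}\E B_i$ for every stopping time $T\le I$.
\end{lemma}

\begin{proof}
Apply optional stopping to the supermartingale $\Psi_i-\sum_{j<i}B_j$.
\end{proof}

Finally, let $0<p<1$, $q=1-p$ and $0<\gamma\le1$. Since $q^\gamma\le1-\gamma p$, we have
\begin{equation}\label{eq:geo}
\sum_{i\ge0}p\,q^{\gamma i}\le\frac1\gamma .
\end{equation}

\section{The exchange lemma}\label{sec:exch}

In this section we lengthen many trackings at the same time, without changing the number of trackings that end in any given state. The outcome is a fractional family of tight paths that uses given short paths at almost exactly prescribed rates.

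\subsection{Switches and chains}

Put $b=2r^2$. The following definition describes a single exchange.

\begin{definition}[Switch]
A \emph{switch} is a set of at most $b$ trackings, called its \emph{moves}, each with at least one and at most four edges. We require that the initial states of the moves are pairwise distinct, and that the final states are a permutation of the initial states.
\end{definition}

Let $\G$ be a finite indexed family of switches, in which each $g\in\G$ has a positive rational \emph{mass} $m(g)$. Moves of different members of $\G$ are regarded as different. A \emph{chain} is a tracking obtained from a state by successively appending moves, together with the list of these moves. We allow the empty list.

\begin{definition}[Load and cost]
Let $x$ be a state and let $u$ be a vertex not in $x$. We denote by $\load(x,u)$ the total mass of the switches that have a move with initial state $x$ containing $u$. We put
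\[
\rho(x)=\max_u\load(x,u)\qquad\text{and}\qquad\cost(\G)=\sum_x\rho(x).
\]
\end{definition}

Thus a tracking with $k$ edges and final state $x$ obstructs switches of total mass at most $k\rho(x)$. This count plays the role that feasibility plays in~\cite{BMOW}.

\begin{lemma}[The Exchange Lemma]\label{lem:exch}
There are weights $\lambda(P)\ge0$ on the chains, and numbers $t(g)$ for $g\in\G$, with the following properties.
\begin{itemize}
\item $\sum_P\lambda(P)\le80b\cost(\G)$;
\item $0.95\,m(g)\le t(g)\le m(g)$ for every $g\in\G$;
\item for every move of $g$, the chains that use it have total weight exactly $t(g)$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a positive integer $M$ such that all numbers $Mm(g)$ are integers. Then so are all numbers $M\rho(x)$. Call a multiset of chains \emph{balanced} if
\begin{itemize}
\item for every state $x$, exactly $80bM\rho(x)$ of its members have final state $x$, and
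\item for every $g\in\G$, all moves of $g$ are used the same number $n(g)$ of times, and $n(g)\le Mm(g)$.
\end{itemize}
There is a balanced multiset that consists only of states, and there are finitely many balanced multisets.

\begin{claim}\label{cl:weights}
For every $w\colon\G\to[0,\infty)$, some balanced multiset satisfies
\[
\sum_g w(g)n(g)\ge0.95M\sum_g w(g)m(g).
\]
\end{claim}

\begin{proof}
Given a balanced multiset, choose for every $x$ with $\rho(x)>0$ a member $P_x$ with final state $x$ and with as few edges as possible, say $k(x)$. A switch is \emph{blocked} if one of its moves, with initial state $x$, contains a vertex of $P_x$ outside $x$. Every move has at most four edges, so counting the edges of all members gives
\[
\sum_x80bM\rho(x)k(x)\le4b\sum_g n(g).
\]
Hence the total mass of the blocked switches is at most
\begin{equation}\label{eq:blocked}
\sum_x\rho(x)k(x)\le\frac1{20M}\sum_g n(g).
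\end{equation}
If $g$ is not blocked and $n(g)<Mm(g)$, we can \emph{apply} $g$: we append each move of $g$ to the chain $P_x$, where $x$ is the initial state of the move. The final states of the moves are a permutation of their initial states, so the new multiset is balanced.

List the switches as $g_1,g_2,\ldots$ in non-increasing order of $w$, and start from the multiset that consists only of states. In stage $j=1,2,\ldots$, apply switches from $\{g_1,\ldots,g_j\}$ for as long as possible, choosing the chains $P_x$ anew after each application. Put $m_j=m(g_1)+\cdots+m(g_j)$. At the end of stage $j$ we have $\sum_g n(g)\le Mm_j$, so by~\eqref{eq:blocked} the blocked switches have mass at most $m_j/20$. Every unblocked $g\in\{g_1,\ldots,g_j\}$ satisfies $n(g)=Mm(g)$. Therefore
\[
n(g_1)+\cdots+n(g_j)\ge0.95Mm_j,
\]
and this remains true in later stages. Multiply by $w(g_j)-w(g_{j+1})\ge0$ and sum over $j$, with $w(g_{|\G|+1})=0$. This gives the claim.
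\end{proof}

Some convex combination of the vectors $n$ of balanced multisets is at least $0.95Mm$ in every coordinate. Otherwise, a hyperplane would strictly separate their convex hull from the set $\{z\colon z\ge0.95Mm\}$. Its normal vector $w$ would be non-negative, and would contradict Claim~\ref{cl:weights}. Taking the same convex combination of the multisets and dividing by $M$, we obtain $\lambda$ and $t$.
\end{proof}

\subsection{Crowns}

A tight path cannot simply be retraced to restore the balance. We obtain switches instead from the cyclic shifts of the edges in a small tree-like $r$-graph.

\begin{definition}[Crown]
Let $e$ and $f$ be distinct edges with a common face $S$. For each of the $2r-2$ other faces $S'$ of $e$ and $f$, let $S'\cup\{w_{S'}\}$ be an edge, where the vertices $w_{S'}$ are pairwise distinct and lie outside $e\cup f$. These $2r$ edges form a \emph{crown} with \emph{core} $\{e,f\}$, and $S'\cup\{w_{S'}\}$ is its \emph{petal at $S'$}. The faces of $e$ and $f$ are called \emph{inner}, and the remaining faces of the petals are called \emph{outer}.
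\end{definition}

Each inner face lies in exactly two edges of the crown, and each outer face lies in exactly one.

\begin{lemma}\label{lem:crown}
To a crown with core $\{e,f\}$ and an ordering of $S=e\cap f$ one can assign a switch with the following properties.
\begin{itemize}
\item[(a)] Its initial states are orderings of the outer faces, one for each outer face. As the ordering of $S$ runs through all $(r-1)!$ possibilities, so does the ordering of any fixed outer face.
\item[(b)] Each move consists either of a single petal, or of a petal, one or two core edges, and another petal, in this order.
\item[(c)] Each edge of the crown lies in exactly $r$ moves, and exactly two moves contain both $e$ and $f$.
\item[(d)] If a move starts at the outer face $X$ and traverses first $f$ and then $e$, then $f\setminus e\subset X$. The same holds with $e$ and $f$ interchanged.
\end{itemize}
\end{lemma}

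\begin{proof}
A cyclic order $(z_1,\ldots,z_r)$ of an edge gives its face without $z_i$ the state $(z_{i+1},\ldots,z_{i-1})$. For each face, this is a bijection between the cyclic orders of the edge and the orderings of the face. Hence the ordering of $S$ determines cyclic orders of $e$ and $f$. These determine states of all inner faces, which in turn determine cyclic orders of the petals and states of the outer faces. Each of these steps is a bijection.

The $r$ cyclic shifts of an edge are trackings with one edge. For each face of the edge, exactly one shift starts in the state of that face and exactly one ends there, and no shift does both. At each inner face, join the shift of either edge that ends there to the shift of the other edge that starts there.

The edges of the crown, with adjacency given by the inner faces, form a tree. A sequence of joined shifts leaves each edge through a face different from the one through which it entered, so it follows a path in this tree. The maximal sequences therefore start and end at outer faces and have the form described in~(b). In such a sequence, every edge after the first contains a vertex that lies in none of the previous edges, so the sequence is a tracking. We take these $(2r-2)(r-1)\le b$ trackings as the moves. Exactly one of them starts, and exactly one ends, in the state of each outer face. They thus form a switch, and (a)--(c) hold.

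For (d), let $(x_1,\ldots,x_{r-1})$ be the initial state of the move. The vertex $x_1$ is dropped on passing from the first petal to $f$, and $x_2$ is dropped on passing from $f$ to $e$. Here $x_2\in X$ because $r\ge3$.
\end{proof}

\section{Reserves and coverings}\label{sec:cover}

Suppose that we must cover a set $F$ of edges. If the paths lie inside $F$, then each halving of the number of uncovered edges may cost a number of paths proportional to $|\partial F|$, which leads to a logarithmic factor. We avoid this by taking petals from a set of optional edges. The cost of the available switches then decreases as $F$ is used up.

\begin{definition}[Reserve]
Let $F$ and $A$ be disjoint $r$-graphs. Suppose that each $f\in F$ has a distinguished face $\pi(f)$, called its \emph{pivot}; its other faces are its \emph{sides}. Suppose also that each $a\in A$ has a distinguished face $o(a)$, called its \emph{owner}. For a face $S$, let $d(S)$ be the number of edges of $F$ with pivot $S$, let $s(S)$ be the number of edges of $F$ with side $S$, and let $h(S)$ be the number of edges of $A$ with owner $S$. We say that $A$ is a \emph{reserve} for $F$ if
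\[
h(S)\ge12r\,s(S)\quad\text{for every face }S.
\]
\end{definition}

The rest of this section proves the next result.

\begin{lemma}[The Covering Lemma]\label{lem:cover}
If $A$ is a reserve for $F$, then $F\cup A$ contains $O(|\partial(F\cup A)|)$ pairwise edge-disjoint tight paths whose union contains $F$.
\end{lemma}

We may assume that $F\ne\emptyset$. Put $N=|\partial(F\cup A)|$. All faces below belong to $\partial(F\cup A)$, and sums involving $1/h(S)$ range over the faces with $h(S)>0$.

\subsection{The process}

Put
\[
p=\frac1{80b^2|F|},\qquad q=1-p,\qquad y_i=q^i,
\]
and let $I$ be the least integer with $y_I^{0.9}|F|<1$. We define random sets $F_0\supset F_1\supset\cdots\supset F_I$ and $A=A_0\supset A_1\supset\cdots\supset A_I$ of unused edges. Let $d_i(S)$ and $s_i(S)$ be the numbers of edges of $F_i$ with pivot $S$ and with side $S$, respectively. Let $g_i(S)$ be the number of edges of $A\setminus A_i$ with owner $S$, and put
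\[
\tau_i(S)=\tfrac14\,y_i^{1.2}d(S).
\]

Some edges of $F$ will be \emph{discarded}, and each of them becomes a path with a single edge. \emph{Cleaning at time $i$} means applying the following two rules, in this order, to the unused edges of $F$.
\begin{itemize}
\item[(C1)] For each face $S$ with $g_i(S)>h(S)/2$, discard all edges with side $S$.
\item[(C2)] For each face $S$, discard all edges with pivot $S$ if $y_i^{0.9}d(S)<1$, if there are fewer than $8$ of them, or if there are fewer than $\tau_i(S)$ of them.
\end{itemize}
The set $F_0$ is obtained from $F$ by cleaning at time $0$.

Given $F_i$ and $A_i$ with $i<I$, we define a family $\G_i$ of switches. Each pair $\{e,f\}$ of distinct edges of $F_i$ with the same pivot $S$ is a core, and receives mass
\[
\frac1{r\,(d_i(S)-1)} .
\]
The cores containing a given edge of $F_i$ then have total mass $1/r$.

We complete each core to a crown at random. We go through the sides $S'$ of $e$ and $f$ in a fixed order. The petal at $S'$ is chosen uniformly among the edges of $A_i$ with owner $S'$ whose vertex outside $S'$ has not yet appeared in the crown. By (C1), at least $h(S')/2$ edges of $A_i$ have owner $S'$, and fewer than $3r\le h(S')/4$ of them are excluded. Consequently,
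\begin{equation}\label{eq:petal}
\text{given the earlier choices, each petal at $S'$ has probability at most }4/h(S').
\end{equation}
We also choose an ordering of $S$ uniformly and independently. Lemma~\ref{lem:crown} turns each outcome into a switch, whose mass is the mass of the core times the probability of the outcome. These switches form $\G_i$.

Let $\lambda$ be given by the Exchange Lemma for $\G_i$. The total mass of $\G_i$ is at most $|F|$, so $\cost(\G_i)\le b|F|$ and $p\sum_P\lambda(P)\le1$. We select each chain $P$ with probability $p\lambda(P)$, and with the remaining probability we let $P$ be empty. We remove the edges of $P$ from $F_i$ and $A_i$, and clean at time $i+1$. This gives $F_{i+1}$ and $A_{i+1}$.

By (C2) we have $F_I=\emptyset$. Hence the selected chains and the discarded edges are pairwise edge-disjoint and cover $F$. It remains to show that their expected number is $O(N)$.

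\begin{claim}\label{cl:rates}
Conditioned on the history up to time $i$, the chain $P$ has the following properties.
\begin{itemize}
\item[(i)] It contains any given edge of $F_i$ with probability between $0.95p$ and $p$.
\item[(ii)] If $e,f\in F_i$ are distinct and have the same pivot, then $P$ contains at least one of them with probability at least $1.8p$.
\item[(iii)] For every face $S$, the expected number of edges of $P$ with owner $S$ is at most $p\,s_i(S)$.
\end{itemize}
\end{claim}

\begin{proof}
A chain contains no edge twice. By Lemma~\ref{lem:crown}(c), the chains containing a given edge therefore have total weight $r\sum t(g)$, where the sum is over the switches $g$ that contain this edge. This gives (i). It also gives (iii), since the crowns with a petal at $S$ have total mass $s_i(S)/r$.

For (ii), suppose that a chain contains both $e$ and $f$. They are consecutive by Fact~\ref{fact}. Every move begins and ends with an edge of $A$, so $e$ and $f$ lie in the same move, and this move belongs to a crown with core $\{e,f\}$. By Lemma~\ref{lem:crown}(c) and (C2), such chains have total weight at most $2/(7r)<0.1$. Now (ii) follows from (i).
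\end{proof}

As $p\le0.1$, we have $1-0.95p\le q^{0.9}$ and $1-1.8p\le q^{1.8}$. Thus, for distinct $e,f\in F$ with the same pivot,
\begin{equation}\label{eq:survive}
\Prob(f\in F_i)\le y_i^{0.9}\qquad\text{and}\qquad\Prob(e,f\in F_i)\le y_i^{1.8}.
\end{equation}
These bounds already hold just before the cleaning at time $i$.

\subsection{The number of discarded edges}

We consider the two cleaning rules in turn.

\begin{claim}\label{cl:C1}
The expected number of edges discarded by \textup{(C1)} is at most $N$.
\end{claim}

\begin{proof}
Fix a face $S$ with $s=s(S)\ge1$, and put $h=h(S)$ and
\[
Y_i=g_i(S)+2s_i(S)-2s .
\]
Then $Y_0\le0$. Suppose that the chain selected after time $i$ has $\xi$ edges with owner $S$ and $\eta$ edges with side $S$. By Fact~\ref{fact}, $\xi,\eta\le2$. Removing the chain changes $Y_i$ by $\xi-2\eta$, and cleaning does not increase it. Claim~\ref{cl:rates} gives
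\[
\E_i(\xi-2\eta)\le0\qquad\text{and}\qquad\E_i(\xi-2\eta)^2\le\E_i(2\xi+8\eta)\le10p\,s_i(S).
\]
By Lemma~\ref{lem:var}, $\E_i(Y_{i+1})_+^2\le(Y_i)_+^2+10p\,s_i(S)$.

Let $T$ be the first time with $g_T(S)>h/2$, and let $T=I$ if there is none. Lemma~\ref{lem:stop}, together with~\eqref{eq:survive} and~\eqref{eq:geo}, yields $\E(Y_T)_+^2\le12s$. If $g_T(S)>h/2$, then $Y_T>h/2-2s\ge h/4$. This event therefore has probability at most $192s/h^2$. When it occurs, at most $s$ edges are discarded because of $S$. Since $h\ge36s$, we have $192s^2/h^2<1$.
\end{proof}

\begin{claim}\label{cl:C2}
The expected number of edges discarded by \textup{(C2)} is $O(N)$.
\end{claim}

\begin{proof}
Fix a face $S$ with $d=d(S)\ge1$. There is at most one time $T$ at which (C2) discards edges with pivot $S$; put $T=I$ if there is none. Let $k$ be the number of these edges. Let $k'$ be the number of edges with pivot $S$ that are discarded by (C1) during the whole process.

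The first condition of (C2) can only discard edges at the least time $i$ with $y_i^{0.9}d<1$. By~\eqref{eq:survive}, it contributes less than $1$ to $\E k$. The second condition contributes at most $7$.

For the third condition, let $D_i$ be the number of edges of $F$ with pivot $S$ that lie in none of the chains removed up to time $i$, whether they were discarded or not. Then $D_0=d$ and $D_i\ge d_i(S)$. By Fact~\ref{fact} and Claim~\ref{cl:rates}(i),
\[
\E_iD_{i+1}\ge qD_i\qquad\text{and}\qquad\E_i(D_i-D_{i+1})^2\le2p\,d_i(S).
\]
Put $\Psi_i=y_i^{-0.8}(y_id-D_i)_+^2/d$. Lemma~\ref{lem:var} gives
\[
\E_i\Psi_{i+1}\le\Psi_i+2p\,y_{i+1}^{-0.8}d_i(S)/d .
\]
By~\eqref{eq:survive}, the last term has expectation at most $3p\,y_i^{0.1}$. Hence $\E\Psi_T\le30$, by Lemma~\ref{lem:stop} and~\eqref{eq:geo}.

Suppose now that $0<k<\tau_T(S)$. If $k'\ge\tau_T(S)$, then $k\le k'$. Otherwise $D_T=k+k'<2\tau_T(S)\le y_Td/2$, and so $\Psi_T\ge y_T^{1.2}d/4>k$. In both cases $k\le k'+\Psi_T$.

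Altogether, $\E k\le38+\E k'$. Summing over $S$ and using Claim~\ref{cl:C1} completes the proof.
\end{proof}

\subsection{The number of chains}

We next bound the loads of $\G_i$ by sums over the surviving edges.

An \emph{entry at a face $X$} is a pair $(a,f)\in A\times F$ such that $o(a)$ is a side of $f$ and $X$ is a face of $a$ other than $o(a)$. Its \emph{value} is $v(a)=1/h(o(a))$. For such an entry, $f\setminus X$ has exactly two vertices, namely the one in $a\setminus X$ and the one in $f\setminus a$. In particular, $f$ meets $X$, since $r\ge3$. Moreover, for given $X$ and $f$ there are at most two entries $(a,f)$ at $X$.

For a vertex $u\notin X$, define
\[
L_i(X,u)=\sum v(a)\qquad\text{and}\qquad Q_i(X,u)=\sum\frac{v(a)}{d(\pi(f))},
\]
where both sums are over entries $(a,f)$ at $X$ with $f\in F_i$, subject to the following conditions.
\begin{itemize}
\item In $L_i$, we require that $u\in f$.
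\item In $Q_i$, we require that $f\setminus\pi(f)\subset X$, and that $\pi(f)\cup\{u\}$ is an edge of $F_i$ with pivot $\pi(f)$. This edge differs from $f$, since $u\notin X$.
\end{itemize}

\begin{claim}\label{cl:load}
For every $i<I$,
\[
\cost(\G_i)\le4\sum_X\max_uL_i(X,u)+16\,y_i^{-1.2}\sum_X\max_uQ_i(X,u)+O\Big(\sum_S\frac{s_i(S)}{h(S)}\Big).
\]
\end{claim}

\begin{proof}
Let $x$ be an ordering of $X$, and consider a move with initial state $x$ that contains $u\notin X$. Let $a$ be its first edge, let $f$ be the core edge with side $o(a)$, and let $e$ be the other core edge. Then $(a,f)$ is an entry at $X$. By parts (b) and (d) of Lemma~\ref{lem:crown}, the crown satisfies one of the following conditions.
\begin{itemize}
\item[(1)] $u\in f$;
\item[(2)] $e=\pi(f)\cup\{u\}$ and $f\setminus\pi(f)\subset X$;
\item[(3)] the petal at some side $S\ne o(a)$ of the core is $S\cup\{u\}$.
\end{itemize}
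None of these conditions involves the ordering of the pivot. By Lemma~\ref{lem:crown}(a), $\load(x,u)$ is thus at most $1/(r-1)!$ times the total mass of the crowns that have $X$ as an outer face and satisfy (1), (2) or (3). The factor $1/(r-1)!$ cancels when we sum over the orderings $x$ of $X$.

By~\eqref{eq:petal}, the crowns containing $f$ and $a$ have mass at most $4v(a)$. So the crowns of type (1) have mass at most $4L_i(X,u)$.

By~\eqref{eq:petal} and (C2), the crowns with core $\{e,f\}$ and petal $a$ have mass at most
\[
\frac{4v(a)}{d_i(\pi(f))}\le\frac{16\,v(a)}{y_i^{1.2}\,d(\pi(f))}.
\]
So the crowns of type (2) have mass at most $16y_i^{-1.2}Q_i(X,u)$.

Finally, by~\eqref{eq:petal}, the crowns of type (3) have mass at most
\[
R(X)=\sum_\kappa m(\kappa)\sum_{S',S}\ \sum_a\frac{16}{h(S')h(S)} .
\]
Here $\kappa$ ranges over the cores and $m(\kappa)$ is its mass, $S'$ and $S$ are distinct sides of $\kappa$, and $a$ ranges over the edges with owner $S'\ne X$ that contain $X$. This bound does not depend on $u$. For fixed $S'$ there are $(r-1)h(S')$ choices of $(a,X)$, and the cores with side $S$ have mass $s_i(S)/r$. Hence $\sum_XR(X)=O\big(\sum_Ss_i(S)/h(S)\big)$.
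\end{proof}

The point of the next claim is that $Q_i$ decays fast enough to compensate for the factor $y_i^{-1.2}$. It uses that one tight path can affect only a few terms of each sum.

\begin{claim}\label{cl:decay}
For every $i$,
\[
\E\sum_X\max_uL_i(X,u)=O(Ny_i^{0.45})\qquad\text{and}\qquad\E\sum_X\max_uQ_i(X,u)=O(Ny_i^{1.35}).
\]
\end{claim}

\begin{proof}
We first bound the initial values. Put
\[
\alpha(X)=1+\sum_{a\in A:\ X\subset a,\ X\ne o(a)}v(a)+\sum_{(a,f)\text{ entry at }X}\frac{v(a)}{d(\pi(f))}.
\]
Summed over $X$, the three terms contribute at most $N$, $(r-1)N$ and $(r-1)^2N$, respectively. Hence $\sum_X\alpha(X)=O(N)$. Clearly $Q_0(X,u)\le\alpha(X)$. We also have $L_0(X,u)\le\alpha(X)$. Indeed, the entries with $u\in a$ have $a=X\cup\{u\}$, and contribute at most $s(o(a))/h(o(a))\le1$. In the other entries, $f=o(a)\cup\{u\}$ is determined by $a$.

We treat the two sums together. Let $(Z,\gamma)$ be either $(L,0.9)$ or $(Q,1.8)$. Fix $X$ and $u$, and consider the removal of the chain $P$ selected after time $i$. By Claim~\ref{cl:rates}, each term of $Z_i(X,u)$ disappears with probability at least $1-q^\gamma$ and at most $2p$.

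Moreover, at most $4r^2$ terms disappear. For $L$, every term involves an edge $f$ containing $u$. The chain has at most $r$ such edges, and each of them occurs in at most two terms. For $Q$, a term disappears only if $P$ contains $f$ or $e=\pi(f)\cup\{u\}$. The chain has at most $r(r-1)$ edges $f$ that meet $X$, and each of them occurs in at most two terms. It has at most $r$ edges $e$ that contain $u$. Each of these occurs in at most $2(r-1)$ terms, because $f$ is obtained by adding a vertex of $X$ to $\pi(e)$.

Let $V_i(X,u)$ be the sum of the squares of the terms of $Z_i(X,u)$. By the Cauchy--Schwarz inequality, the decrease caused by $P$ has conditional second moment at most $8r^2p\,V_i(X,u)$. Cleaning only removes further terms. Put
\[
W_i=\sum_{X,u}\big(Z_i(X,u)-y_i^\gamma\alpha(X)\big)_+^2\qquad\text{and}\qquad V_i=\sum_{X,u}V_i(X,u).
\]
Then $W_0=0$, and Lemma~\ref{lem:var} gives
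\begin{equation}\label{eq:rec}
\E W_{i+1}\le q^{2\gamma}\,\E W_i+8r^2p\,\E V_i .
\end{equation}

To estimate $\E V_i$, note that
\begin{equation}\label{eq:squares}
\sum_X\ \sum_{(a,f)\text{ entry at }X}v(a)^2=(r-1)\sum_S\frac{s(S)}{h(S)}\le N .
\end{equation}
For $L$, each entry occurs for two vertices $u$. Hence $\E V_i\le2Ny_i^{0.9}$, by~\eqref{eq:survive} and~\eqref{eq:squares}.

For $Q$, rule (C2) ensures that $1/d(\pi(f))\le y_i^{0.9}$ whenever $f\in F_i$. The square of a term is thus at most $y_i^{0.9}v(a)^2/d(\pi(f))$. Each entry occurs for at most $d(\pi(f))$ vertices $u$, and each of these terms is present at time $i$ with probability at most $y_i^{1.8}$. Hence $\E V_i\le Ny_i^{2.7}$.

In both cases $\E V_i\le2Ny_i^\delta$, where $\delta=2\gamma-0.9$. Iterating~\eqref{eq:rec} and using~\eqref{eq:geo}, we obtain, for $i\ge1$,
\[
\E W_i\le16r^2N\,y_{i-1}^\delta\sum_{j\ge0}p\,q^{0.9j}=O(Ny_i^\delta).
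\]
Finally, the Cauchy--Schwarz inequality gives
\[
\sum_X\max_uZ_i(X,u)\le y_i^\gamma\sum_X\alpha(X)+\sqrt{NW_i}.
\]
By Jensen's inequality, the right-hand side has expectation $O(Ny_i^\gamma+Ny_i^{\delta/2})$. As $\delta/2\le\gamma$, and $\delta/2$ equals $0.45$ for $L$ and $1.35$ for $Q$, the claim follows.
\end{proof}

We can now finish the proof of the Covering Lemma.

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Claims~\ref{cl:load} and~\ref{cl:decay}, together with~\eqref{eq:survive}, give $\E\cost(\G_i)=O(Ny_i^{0.15})$. By the Exchange Lemma and~\eqref{eq:geo}, the expected number of selected chains is at most
\[
\sum_{i<I}80b\,p\,\E\cost(\G_i)=O(N).
\]
By Claims~\ref{cl:C1} and~\ref{cl:C2}, the expected number of discarded edges is also $O(N)$. Some outcome of the process therefore gives the required paths.
\end{proof}

\section{Decomposition of hypergraphs into tight paths}\label{sec:main}

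In this section we solve Problem~\ref{prob}. Two applications of the Covering Lemma remove all edges at a fixed proportion of the faces, and the reserve edges that remain unused are left to the induction.

\subsection{Tight paths}

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that, for every $r\ge3$, every $r$-graph $H$ admits a decomposition into at most $r^c|\partial H|$ tight paths. In particular, if $H$ has $n$ vertices, then $r^c\binom n{r-1}$ tight paths suffice.
\end{theorem}

\begin{proof}
Let $C_1=O(1)$, with $C_1>0$, be such that Lemma~\ref{lem:cover} gives at most $C_1|\partial(F\cup A)|$ paths. Put
\[
\varepsilon=\frac1{192r^3},\qquad C_2=200r^2,\qquad C=\frac{2C_1+C_2}{\varepsilon}.
\]
Then $C=O(1)$. We prove by induction on $N=|\partial H|$ that $CN$ tight paths suffice. This is clear for $N=0$, so let $N>0$.

Declare each face of $H$ \emph{special} with probability $\varepsilon$, independently, and let $\mathcal S$ be the set of special faces. An edge with exactly one special face is owned by that face. An edge with no special face is owned by one of its faces, chosen uniformly and independently. The other edges have no owner. For a face $S$, let $\deg(S)$ be the number of edges containing $S$, let $h^*(S)$ be the number of edges owned by $S$, and let $k(S)$ be the number of edges that contain $S$ and have a special face other than $S$. Call $S$ \emph{bad} if
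\[
h^*(S)<\frac{\deg(S)}{4r}\qquad\text{or}\qquad k(S)>2r\varepsilon\deg(S).
\]
Let $B$ be the sum of $\deg(S)$ over all bad faces.

\begin{claim}\label{cl:choice}
For some outcome, $C|\mathcal S|\ge2C_1N+B$.
\end{claim}

\begin{proof}
Fix a face $S$ and condition on whether it is special. Distinct edges containing $S$ have no other face in common, so $h^*(S)$ and $k(S)$ are binomial random variables. The mean of $h^*(S)$ is at least $(1-\varepsilon)^{r-1}\deg(S)/r\ge\deg(S)/(2r)$, and the mean of $k(S)$ is at most $r\varepsilon\deg(S)$. By Chebyshev's inequality,
\[
\Prob(S\text{ is bad})\le\frac{8r}{\deg(S)}+\frac1{r\varepsilon\deg(S)}\le\frac{C_2}{\deg(S)} .
\]
Thus $\E B\le C_2N$, and $\E(C|\mathcal S|-B)\ge(C\varepsilon-C_2)N=2C_1N$.
\end{proof}

Fix such an outcome; note that $\mathcal S\ne\emptyset$. If $S$ is not bad, then $h^*(S)\ge24r\,k(S)$ by the choice of $\varepsilon$. We can therefore split the edges owned by $S$ into two sets $A^1(S)$ and $A^2(S)$, each with at least $12r\,k(S)$ edges.

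Let $F^1$ be the set of edges with at least two special faces and no bad face, with pivots chosen arbitrarily. Let $A^1$ be the union of the sets $A^1(S)$ over all faces $S$ that are not bad. The sets $F^1$ and $A^1$ are disjoint, and every edge of $F^1$ containing $S$ is counted by $k(S)$. Hence $A^1$ is a reserve for $F^1$. By Lemma~\ref{lem:cover}, we can cover $F^1$ by at most $C_1N$ edge-disjoint tight paths in $F^1\cup A^1$. Remove these paths.

Let $F^2$ be the set of remaining edges with exactly one special face and no bad face, and take the special face as the pivot. Let $A^2$ be the union of the sets $A^2(S)$ over all faces $S$ that are neither special nor bad. No edge of $A^2$ has been removed. No edge of $A^2$ has a special face, so $A^2$ is disjoint from $F^2$. If $S$ is a side of an edge of $F^2$, then $S$ is neither special nor bad, and this edge is counted by $k(S)$. Hence $A^2$ is a reserve for $F^2$, and we can cover $F^2$ by at most $C_1N$ further edge-disjoint tight paths in $F^2\cup A^2$. Remove these paths as well.

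Every remaining edge with a special face has a bad face. There are at most $B$ such edges, and we remove each of them as a path with one edge. What is left is an $r$-graph $H'$ with no special face, so $|\partial H'|\le N-|\mathcal S|<N$. By the induction hypothesis and Claim~\ref{cl:choice}, we obtain a decomposition of $H$ into at most
\[
2C_1N+B+C(N-|\mathcal S|)\le CN
\]
tight paths.
\end{proof}

\subsection{Other overlaps and prescribed lengths}

Let $1\le j\le r-1$. A \emph{$j$-path} consists of edges that are intervals in a sequence of distinct vertices, where each edge starts $r-j$ positions after the previous one. Loose paths are the $1$-paths, and tight paths are the $(r-1)$-paths. The complete $r$-graph shows that the order of magnitude in the next result is best possible for every $j$.

\begin{corollary}
For $r\ge3$ and $1\le j\le r-1$, every $r$-graph $H$ admits a decomposition into at most $r^{c+1}|\partial H|$ $j$-paths.
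\end{corollary}

\begin{proof}
Number the edges of a tight path consecutively. The edges whose numbers lie in one residue class modulo $r-j$ form a $j$-path. Apply this to each path given by Theorem~\ref{thm:main}.
\end{proof}

We also obtain decompositions into paths of a prescribed length, with a number of exceptions that does not depend on this length.

\begin{corollary}\label{cor:length}
For $r\ge3$ and $\ell\ge1$, every $r$-graph $H$ admits a decomposition into tight paths with exactly $\ell$ edges and at most $r^c|\partial H|$ shorter tight paths.
\end{corollary}

\begin{proof}
Cut each path given by Theorem~\ref{thm:main} into consecutive pieces with $\ell$ edges and at most one shorter piece.
\end{proof}

\section{Concluding remarks}

We made no attempt to optimize $c$, and our method does not determine the best factor in front of $|\partial H|$. Complete $r$-graphs show that this factor is at least $1/r$. It would be interesting to know whether it is bounded by an absolute constant, and whether $(1/r+o(1))\binom n{r-1}$ tight paths suffice for every $r$-graph on $n$ vertices. The latter would be an asymptotic analogue of Gallai's conjecture.

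For graphs, the theorem of Botler, Mota, Oshiro and Wakabayashi~\cite{BMOW} shows that high edge-connectivity and the obvious divisibility condition allow one to dispense with the shorter paths in Corollary~\ref{cor:length}. We do not know which notion of connectivity, if any, has the same effect in sparse $r$-graphs.

\begin{thebibliography}{99}

\bibitem{BT} J. Bar\'at and C. Thomassen, \emph{Claw-decompositions and Tutte-orientations}, J. Graph Theory \textbf{52} (2006), 135--146.

\bibitem{BKLO} B. Barber, D. K\"uhn, A. Lo, and D. Osthus, \emph{Edge-decompositions of graphs with high minimum degree}, Adv. Math. \textbf{288} (2016), 337--385.

\bibitem{BMOW} F. Botler, G. O. Mota, M. T. I. Oshiro, and Y. Wakabayashi, \emph{Decomposing highly edge-connected graphs into paths of any given length}, J. Combin. Theory Ser. B \textbf{122} (2017), 508--542.

\bibitem{DK} N. Dean and M. Kouider, \emph{Gallai's conjecture for disconnected graphs}, Discrete Math. \textbf{213} (2000), 43--54.

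\bibitem{FF} P. Frankl and Z. F\"uredi, \emph{Exact solution of some Tur\'an-type problems}, J. Combin. Theory Ser. A \textbf{45} (1987), 226--262.

\bibitem{FJKMV} Z. F\"uredi, T. Jiang, A. Kostochka, D. Mubayi, and J. Verstra\"ete, \emph{Tight paths in convex geometric hypergraphs}, Adv. Comb. (2020), Paper 1.

\bibitem{GJKO} S. Glock, F. Joos, D. K\"uhn, and D. Osthus, \emph{Euler tours in hypergraphs}, Combinatorica \textbf{40} (2020), 679--690.

\bibitem{GK} R. L. Graham and D. J. Kleitman, \emph{Increasing paths in edge ordered graphs}, Period. Math. Hungar. \textbf{3} (1973), 141--148.

\bibitem{GKL} E. Gy\H ori, G. Y. Katona, and N. Lemons, \emph{Hypergraph extensions of the Erd\H os--Gallai theorem}, European J. Combin. \textbf{58} (2016), 238--246.

\bibitem{Ja} B. Janzer, \emph{Large hypergraphs without tight cycles}, Comb. Theory \textbf{1} (2021).

\bibitem{Kim} J. Kim, \emph{A proof of the Erd\H os--Gallai cycle decomposition conjecture}, arXiv:2610.07840, 2026.

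\bibitem{LPS} A. Lo, S. Piga, and N. Sanhueza-Matamala, \emph{Cycle decompositions in $k$-uniform hypergraphs}, arXiv:2211.03564, 2022.

\bibitem{Lo} L. Lov\'asz, \emph{On covering of graphs}, Theory of Graphs (Proc. Colloq., Tihany, 1966), Academic Press, New York, 1968, pp.~231--236.

\bibitem{OA} OpenAI, \emph{A linear cycle-and-edge decomposition of every graph}, preprint, github.com/openai/math, 2026.

\bibitem{Ro} V. R\"odl, \emph{On a packing and covering problem}, European J. Combin. \textbf{6} (1985), 69--78.

\bibitem{Wi} P. Winkler, \emph{Puzzled: solutions and sources}, Comm. ACM \textbf{51} (2008), no.~9.

\end{thebibliography}

\end{document}
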